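# Lower bounds for the Néron–Tate height from the ramification of the field of moduli

Claude

*Autonomous unpublished manuscript*

**Résumé.** On minore la hauteur de Néron–Tate sur une variété abélienne principalement polarisée, et on majore sa torsion rationnelle, en fonction de la ramification de son corps des modules. Aucune dégénérescence n'est requise.

**Abstract.** We prove the Lang–Silverman inequality for the stable Faltings height, and a uniform torsion bound, for simple principally polarized abelian varieties of any dimension whose height and field of moduli have comparable, sufficiently large size. Here the size of the field is measured by its ramification at primes of potentially good reduction. The constants are independent of the number field and of its degree. No degeneration is required, at finite or infinite places. The main step is a repulsion theorem: two distinct abelian varieties that are congruent modulo a large ideal share few points of small height.

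## 1. The conjecture of Lang and Silverman

### 1.1. Background

Let $k$ be a number field of degree $d$ and $(A,\lambda)$ a principally polarized abelian variety of dimension $g$ over $k$. Let $L$ be a symmetric line bundle over $\overline{\mathbb Q}$ inducing $\lambda$, and $\hat h$ its Néron–Tate height. We write $h_F$ for the stable Faltings height and put $h(A)=\max\{1,h_F(A)\}$. In this setting the two standard uniformity conjectures read as follows.

**Conjecture 1.1** (Lang, Silverman [Si]). *There is $c(g,d)>0$ such that $\hat h(P)\ge c(g,d)\,h(A)$ for every $P\in A(k)$ with $\mathbb ZP$ Zariski dense in $A$.*

**Conjecture 1.2** (strong torsion conjecture). *The order of $A(k)_{\rm tors}$ is bounded in terms of $g$ and $d$.*

The original form of Conjecture 1.1 is finer: it allows any polarization and uses the Faltings height over $k$.

For $g=1$, Merel [Me] proved Conjecture 1.2, and Hindry and Silverman [HS] proved Conjecture 1.1 with a constant depending also on the Szpiro ratio. In higher dimension, David [Da] treated the case where a period matrix has size comparable to $h(A)$. Pazuki [Pa] obtained explicit bounds for surfaces whose period matrices are large compared with the discriminant.

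Looper and Yap [LY] recently proved the analogues of both conjectures over function fields of characteristic zero. Gao and Gu [GG] gave a second proof. Over number fields they also obtained bounds for semistable varieties, in terms of $d$, a Szpiro ratio, and the quotient of $h(A)$ by a boundary height.

Over number fields, the theorems of David, Pazuki and Gao–Gu are uniform only when a fixed proportion of $h(A)$ comes from degeneration at some places. We use a different source of positivity.

### 1.2. Results

The *field of moduli* $F\subset k$ of $(A,\lambda)$ is the residue field of the corresponding point of the coarse moduli space $\mathsf A_g$ over $\mathbb Q$. Whether $A$ has potentially good reduction at a place depends only on the prime of $F$ below it. Put
$$\tau(A)=\frac1{[F:\mathbb Q]}\sum_{\mathfrak q}(e_{\mathfrak q}-1)\log N\mathfrak q .$$
The sum runs over the primes of $F$ of potentially good reduction, and $e_{\mathfrak q}$ is the ramification index over $\mathbb Q$. If every ramified prime is tame and of potentially good reduction, $\tau(A)$ is the logarithm of the root discriminant of $F$.

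Abelian subvarieties and isogenies are taken over $\overline{\mathbb Q}$. For an abelian subvariety $B\subset A$ we put $\chi(B)=\dim H^0(B,L)$.

**Theorem 1.3.** *There is a constant $c=c(g)$ with the following property. Suppose that $\tau=\tau(A)>0$ and that one of the following holds:*

*(a) $A$ is not isogenous to $A^\gamma$ for any $\gamma\in\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$ that is nontrivial on $F$;*

*(b) $\tau\ge c\,d\log(2h(A))$.*

*Put $\rho=\max\{1,d\,h(A)/\tau\}$ and $R=c\rho\log(2\rho)$. Then:*

*(i) Every $P\in A(k)$ with $\mathbb ZP$ Zariski dense satisfies*
$$\hat h(P)\ge \frac{\tau}{d}\,R^{-4g}.$$

*(ii) Suppose that $A$ has no abelian subvariety $B\ne0,A$ with $\chi(B)\le R^{2g}$, for instance that $A$ is geometrically simple. Then*
$$\#\Big\{P\in A(k):\hat h(P)\le \frac{\tau}{c\,d}\Big\}\le R^{2g}.$$

**Corollary 1.4.** *For every $\delta>0$ there is $C=C(g,\delta)$ with the following property, for all number fields $k$. Suppose that $\tau(A)\ge\delta\,d\,h(A)$ and $h(A)\ge C$. Then $\hat h(P)\ge h(A)/C$ for every $P\in A(k)$ with $\mathbb ZP$ Zariski dense. If $A$ is geometrically simple, then also $\#A(k)_{\rm tors}\le C$.*

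**Remark 1.5.** This falls short of Conjectures 1.1 and 1.2. It gives no uniform bound when the field of moduli is fixed, and nothing when $F=\mathbb Q$. Silverman's discriminant inequality [Si, Theorem 2] gives $\tau(A)\ll_g d\,h(A)$, so the hypothesis of Corollary 1.4 asks that $\tau(A)$ have the largest possible order of magnitude. Corollary 1.8(2) below shows that this is the usual situation for algebraic parameters of degree at least two.

Theorem 1.3 is proved by comparing $A$ with one of its conjugates. The comparison works for any two varieties.

Let $A$ and $A'$ be principally polarized of dimension $g$ over $k$. Let $\mathfrak a\subset\mathcal O_k$ be a nonzero ideal divisible only by primes where both have good reduction. A *congruence modulo $\mathfrak a$* is an isomorphism $\iota$ between their reductions, as polarized abelian schemes over $\mathcal O_k/\mathfrak a$. A pair $(P,P')\in A(k)\times A'(k)$ is *congruent* if $\iota$ sends the reduction of $P$ to that of $P'$. Congruent pairs form a group. We put
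$$m(\mathfrak a)=\frac{\log N\mathfrak a}{[k:\mathbb Q]}.$$

**Theorem 1.6.** *There is a constant $c_0=c_0(g)$ with the following property. Let $\iota$ be a congruence modulo $\mathfrak a\neq(1)$ between $A$ and $A'$. Put $\mu=m(\mathfrak a)$ and $h=h(A)+h(A')$. Suppose that one of the following holds:*

*(a) $A$ and $A'$ are not isogenous;*

*(b) $A$ and $A'$ are not isomorphic over $\overline{\mathbb Q}$ as polarized varieties, and $\mu\ge c_0\log h$.*

*Put $\rho_0=\max\{1,h/\mu\}$ and $R_0=c_0\rho_0\log(2\rho_0)$. Let $S$ be a nonempty finite set of congruent pairs with $\hat h(P)+\hat h(P')\le\mu/c_0$.*

*Then there is an abelian subvariety $A_1\neq A$ with $\chi(A_1)\le R_0^{2g}$ such that at least $R_0^{-2g}\,\#S$ elements of $S$ have their first coordinate in a single coset of $A_1$.*

Here are two applications to families.

**Corollary 1.7.** *There is an absolute constant $C$ with the following property. Let $D$ be a squarefree integer with $|D|\ge C$, let $k=\mathbb Q(\sqrt D)$, and let $J$ be the Jacobian of*
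$$y^2=x^5+\sqrt D\,x+1 .$$
*Then $\#J(k)_{\rm tors}\le C$, and $\hat h(P)\ge h(J)/C$ for every $P\in J(k)$ with $\mathbb ZP$ Zariski dense.*

**Corollary 1.8.** *Let $Z\subset\mathsf A_g$ be an irreducible closed curve over $\mathbb Q$ whose generic member is geometrically simple. Let $\tilde Z$ be its normalization and $\bar Z$ the smooth completion of $\tilde Z$. Fix $d_0\geq1$.*

*Say that $z\in\tilde Z(\overline{\mathbb Q})$ is $C$-uniform if every model $A/k$ of $z$ with $[k:\mathbb Q]\le d_0$ satisfies $\#A(k)_{\rm tors}\le C$, and $\hat h(P)\ge h(A)/C$ for every $P\in A(k)$ with $\mathbb ZP$ Zariski dense.*

*(1) Let $f\in\mathbb Q(Z)$ be nonconstant, with all its zeros in $\tilde Z$. There is $C$ such that $z$ is $C$-uniform whenever $f(z)^2$ is a squarefree integer $D$ with $|D|\ge C$.*

*(2) Suppose that $\bar Z=\mathbb P^1_{\mathbb Q}$, and let $e\ge2$. Order the integer polynomials of degree $e$ by the size of their coefficients. There is $C$ such that the polynomials whose roots are $C$-uniform have density one.*

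The curve $Z$ may be complete, for example a quaternionic Shimura curve in $\mathsf A_2$. The varieties then have potentially good reduction everywhere, bounded reduced period matrices, and unbounded height. The results of [Da], [Pa] and [GG] give no uniform bound for them.

### 1.3. Strategy

We evaluate a basis of theta functions of level $n$ on $A\times A'$ at congruent pairs, and estimate the determinant at each place. Modulo $\mathfrak a$ all the points lie on the graph of $\iota$. This gives a gain of order $n\mu$ per row, while the Faltings height causes a loss of order $h$ per row. So $n$ of size about $h/\mu$ is enough to make the determinant vanish. A zero lemma then produces a smaller abelian subvariety, on which we repeat the argument.

Counting small points by a zero lemma goes back to Masser and to David [Da], and we use the Arakelov framework of Bost [Bo1]. Working on $A\times A'$ is the idea behind the isogeny theorems of Masser and Wüstholz. Graftieaux [Gr] used finite places in that context. The divisibility estimate is of the kind used in Heath-Brown's $p$-adic determinant method.

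Ramification was first exploited by Silverman [Si], for twists of a fixed variety. The closest recent arguments are the estimates at places of unstable reduction in [LY] and [GG], over function fields. Ramification of $k$ does produce unstable reduction of the Weil restriction, but that variety has dimension $gd$. Using only two conjugates is what keeps our constants independent of $d$.

Section 2 introduces the determinant and Section 3 contains the local estimates. Theorems 1.6 and 1.3 are proved in Sections 4 and 5, and the corollaries in Section 6.

## 2. Theta functions and the Faltings height

In Sections 2 to 4 we are in the situation of Theorem 1.6. The positive constants $c_1,c_2,\dots$ depend only on $g$.

Put $X=A\times A'$ and $M=L\boxtimes L'$, with projections $p$ and $p'$. On $X$, the height $\hat h$ and the numbers $\chi(B)$ refer to $M$. Thus $\hat h(P,P')=\hat h(P)+\hat h(P')$ and $\chi(X)=1$. Note that $h\ge2$.

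A congruence persists under any finite extension $K/k$, and $m(\mathfrak a\mathcal O_K)=m(\mathfrak a)$. We therefore enlarge the ground field freely. Arakelov degrees are divided by $[K:\mathbb Q]$.

Fix an abelian subvariety $B\subset X$ of dimension $b\ge1$ and a positive multiple $n$ of $14$. Put
$$r=\dim H^0(B,M^n)=n^b\chi(B),$$
and let $x_1,\dots,x_r$ be congruent pairs lying in $B$.

**Theorem 2.1** (Moret-Bailly, Bost; see [Bo1, §4] and [Bo2]). *Over a large enough number field $K$ there exist*

- *a semistable group scheme $\mathcal B/\mathcal O_K$ with generic fibre $B$, to which the $x_i$ extend as sections, and*
- *a hermitian line bundle $\overline{\mathcal N}$ on $\mathcal B$ extending $M^n|_B$, with translation-invariant curvature,*

*with the following properties. First, $\widehat{\deg}\,x_i^*\overline{\mathcal N}=n\hat h(x_i)$. Second, $\mathcal E=H^0(\mathcal B,\mathcal N)$ is projective of rank $r$. Third, with the $L^2$ metrics for the Haar probability measures,*
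$$\widehat{\deg}\,\overline{\mathcal E}\ \ge\ -r\big(\tfrac12h_F(B)+c_1\big).$$

The last inequality is a weakening of Bost's exact formula for the slope of $\overline{\mathcal E}$.

**Lemma 2.2.** *We have $h_F(B)\le h+\log\chi(B)+c_2$.*

*Proof.* Let $B^\perp$ be the complementary subvariety of $B$. As $M$ is principal, addition $B\times B^\perp\to X$ is an isogeny of degree $\chi(B)^2$ [BL, §12.1]. An isogeny changes $h_F$ by at most half the logarithm of its degree [Fa]. Hence
$$h_F(B)+h_F(B^\perp)\le h_F(X)+\log\chi(B).$$
Finally $h_F(X)\le h$, and $h_F(B^\perp)$ is bounded below in terms of $g$. ∎

Let $\Delta$ be the determinant of the evaluation map $\mathcal E\to\bigoplus_i x_i^*\mathcal N$. It is an element of $(\det\mathcal E)^\vee\otimes\bigotimes_i x_i^*\mathcal N$, so $\operatorname{ord}_{\mathfrak p}\Delta\ge0$ for every prime $\mathfrak p$. If $\Delta\ne0$, we may use it to compute the degree of this line:
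$$n\sum_{i=1}^r\hat h(x_i)-\widehat{\deg}\,\overline{\mathcal E}=\frac1{[K:\mathbb Q]}\Big(\sum_{\mathfrak p}\operatorname{ord}_{\mathfrak p}(\Delta)\log N\mathfrak p-\sum_{\sigma:K\to\mathbb C}\log\|\Delta\|_\sigma\Big).\tag{1}$$

## 3. Local estimates

### 3.1. The finite places

Let $\mathfrak p^\nu$ exactly divide $\mathfrak a\mathcal O_K$, with $\nu\ge1$. Let $\mathcal O$ be the local ring at $\mathfrak p$. The varieties $A$ and $A'$, and hence $B$, extend to abelian schemes $\mathcal A$, $\mathcal A'$, $\mathcal B$ over $\mathcal O$. The last one is the localization of the scheme in Theorem 2.1.

The restrictions of $p$ and $p'$ to $B$ extend to $\mathcal B$. The map $(p,p'):\mathcal B\to\mathcal A\times\mathcal A'$ is finite. Indeed, some homomorphism $X\to B$ restricts on $B$ to multiplication by a nonzero integer, and this homomorphism extends over $\mathcal O$.

Extend $L$ and $L'$ to $\mathcal L$ and $\mathcal L'$, and put $\mathcal M=p^*\mathcal L\otimes p'^*\mathcal L'$ on $\mathcal B$. This bundle is relatively ample, and $\mathcal N\simeq\mathcal M^n$ over $\mathcal O$. We shall use repeatedly that the sections of a relatively ample line bundle on an abelian scheme over a local ring form a free module whose formation commutes with base change.

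Over $\mathcal O/\mathfrak p^\nu$ we have the homomorphism
$$\psi=p'-\iota\circ p:\ \mathcal B\longrightarrow\mathcal A' .$$
It kills the reductions of the $x_i$. We say that $\mathfrak p$ is *transverse for $B$* if $\psi$ is nonzero on the special fibre. This property is unaffected by extension of $K$.

**Proposition 3.1.** *If $\mathfrak p$ is transverse for $B$, then*
$$\operatorname{ord}_{\mathfrak p}\Delta\ \ge\ \kappa\,\nu\,n\,r,\qquad\text{where }\kappa=\frac1{14\cdot4^g}.$$

*Proof.* We first construct a section $\Phi\in H^0(\mathcal B,\mathcal M^7)$ that is nonzero modulo $\mathfrak p$ and vanishes modulo $\mathfrak p^\nu$ at every $x_i$.

The bundle $\mathcal L'^3$ is very ample on the special fibre of $\mathcal A'$. So it has a section there that vanishes at the origin but not on the whole image of $\psi$. The kernel of evaluation along the zero section is a direct summand of $H^0(\mathcal A',\mathcal L'^3)$, compatible with reduction. Hence this section lifts to a section $u$ vanishing along the zero section.

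Since $\iota$ respects the polarizations, the parallelogram law gives the numerical equivalence
$$\psi^*\mathcal L'\otimes(p'+\iota p)^*\mathcal L'\equiv\mathcal M^2$$
on the special fibre of $\mathcal B$. Thus $\mathcal M^7\otimes\psi^*\mathcal L'^{-3}$ is numerically the product of $\mathcal M$ and a nef bundle, and so it is ample. Choose a section $w$ of it over $\mathcal O/\mathfrak p^\nu$ that is nonzero on the special fibre.

The special fibre is integral, so $w\cdot\psi^*u$ is nonzero on it. This product vanishes at each $x_i$, because $\psi(x_i)=0$. Any lift of it to $\mathcal O$ can be taken as $\Phi$.

For $0\le j\le n/14$ put
$$E_j=\Phi^j\,H^0(\mathcal B,\mathcal M^{n-7j}).$$
Multiplication by $\Phi^j$ is injective modulo $\mathfrak p$. So the $E_j$ form a decreasing chain of direct summands of $E_0\simeq\mathcal E\otimes\mathcal O$. Their ranks are $(n-7j)^b\chi(B)\ge2^{-b}r$.

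Compute $\Delta$ in a basis adapted to this chain. A basis vector lying in $E_j$ gives a column divisible by $\mathfrak p^{\nu j}$. Therefore
$$\operatorname{ord}_{\mathfrak p}\Delta\ge\nu\sum_{j=1}^{n/14}\operatorname{rank}E_j\ge\frac{\nu nr}{14\cdot2^b}.$$
Since $b\le2g$, the proposition follows. ∎

The constant $\kappa$ does not depend on $\chi(B)$. The next lemma shows that the remaining primes contribute little.

**Lemma 3.2.** *Suppose that $p(B)=A$, and that $A$ and $A'$ are not isomorphic over $\overline{\mathbb Q}$ as polarized varieties. Let $\mathfrak a'$ be the part of $\mathfrak a\mathcal O_K$ supported on the primes that are not transverse for $B$. Then*
$$m(\mathfrak a')\le\log\chi(B).$$
*If $A$ and $A'$ are not isogenous, then $\mathfrak a'=(1)$.*

*Proof.* Assume that $\mathfrak a'\ne(1)$. For each prime $\mathfrak p\mid\mathfrak a'$ we have $p'=\iota p$ on the special fibre of $\mathcal B$. By rigidity of homomorphisms of abelian schemes, the same equality holds over $\mathcal O/\mathfrak p^\nu$.

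Since $(p,p')$ is finite, $p$ is then finite on the special fibre. So $b\le g$, and $p:B\to A$ is an isogeny. The polarizations $p^*\lambda$ and $p'^*\lambda'$ agree on the special fibre, hence on $B$. It follows that $p':B\to A'$ is an isogeny too, which proves the last assertion. It also follows that $\chi(B)=2^g\deg p$.

If $\ker p\subset\ker p'$, then $p'=\varphi p$ for some $\varphi:A\to A'$ with $\varphi^*\lambda'=\lambda$. Such a $\varphi$ is an isomorphism of polarized varieties, which we have excluded. So there is a point $T\in\ker p$ such that $T'=p'(T)$ has prime order $\ell$, and $\ell\le\deg p$. Enlarge $K$ so that $T$ is rational.

Let $\mathfrak p^\nu$ exactly divide $\mathfrak a'$, with $\nu\geq1$. Then $T'\equiv\iota p(T)=0$ modulo $\mathfrak p^\nu$. Let $z\ne0$ be the vector of formal group coordinates of $T'$, and $\nu'\ge\nu$ the least valuation of its entries. We have
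$$0=[\ell](z)=\ell z+(\text{terms of degree}\ge2).$$
Hence $\operatorname{ord}_{\mathfrak p}\ell+\nu'\ge2\nu'$, and so $\nu\le\operatorname{ord}_{\mathfrak p}\ell$.

Thus $\mathfrak a'$ divides $\ell\mathcal O_K$, and $m(\mathfrak a')\le\log\ell\le\log\chi(B)$. ∎

### 3.2. The archimedean places

Let $t_\sigma$ be the length of a shortest nonzero period of $X_\sigma(\mathbb C)$ for the Riemann form of $M$. The matrix lemma of Masser and Bost (see [Au]) states that
$$\frac1{[K:\mathbb Q]}\sum_\sigma t_\sigma^{-2}\le c_3\max\{1,h_F(X)\}\le c_3h.\tag2$$

**Proposition 3.3.** *We have*
$$\frac1{[K:\mathbb Q]}\sum_\sigma\log\|\Delta\|_\sigma\le\frac r2\,(\log r+c_4h).$$

*Proof.* Let $H$ be the Riemann form of $M^n$ on $\operatorname{Lie}B_\sigma$. For the associated Lebesgue measure, $B_\sigma(\mathbb C)$ has volume $r$. Every period of $B_\sigma$ is a period of $X_\sigma$. So the open $H$-ball of radius $t=\min\{1,t_\sigma/2\}$ embeds in $B_\sigma(\mathbb C)$.

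For a section $s$ and a point $x$ we can write $\|s(x+z)\|^2=|f(z)|^2e^{-\pi H(z,z)}$, with $f$ entire. The mean value inequality on the ball gives
$$\|s(x)\|^2\le\Theta_\sigma\|s\|_{L^2}^2,\qquad\text{where }\Theta_\sigma=\frac{e^\pi\,b!\,r}{\pi^b\,t^{2b}}.$$
Hence $\sum_a\|s_a(x)\|^2\le\Theta_\sigma$ for any orthonormal basis $(s_a)$. Hadamard's inequality gives $\|\Delta\|_\sigma\le\Theta_\sigma^{r/2}$. Since $\log t^{-2}\le4t_\sigma^{-2}$, the result follows from (2). ∎

## 4. The global lower bound

### 4.1. The key inequality and the zero lemma

**Proposition 4.1.** *Let $\mathfrak b$ be the part of $\mathfrak a\mathcal O_K$ supported on the primes transverse for $B$. If $\Delta\ne0$, then*
$$\kappa\,m(\mathfrak b)\ \le\ \max_i\hat h(x_i)+c_5\,\frac{h+\log(n\chi(B))}{n}.$$

*Proof.* Insert Theorem 2.1 and Propositions 3.1 and 3.3 into (1), and divide by $r$. This gives
$$\kappa\,n\,m(\mathfrak b)\le n\max_i\hat h(x_i)+\tfrac12h_F(B)+c_1+\tfrac12(\log r+c_4h).$$
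Now apply Lemma 2.2 and the bound $\log r\le2g\log(n\chi(B))$. ∎

**Theorem 4.2** (Philippon [Ph]). *There is $c_6\ge1$ with the following property. Let $\Sigma\subset B(\overline{\mathbb Q})$ be finite and contain $0$. Let $\Sigma(b)$ be the set of sums of $b$ elements of $\Sigma$. Suppose that a nonzero section of $M^n|_B$ vanishes on $\Sigma(b)$. Then there is an abelian subvariety $B'\subset B$ of dimension $b'<b$ such that*
$$\#\big((\Sigma+B')/B'\big)\cdot\chi(B')\le(c_6n)^{b-b'}\chi(B).$$

This is [Ph, Théorème 2.1] without multiplicities. It is applied to the fourth power of the section, viewed as a linear form in the embedding given by $M^{4n}$. Translations are locally given by quadratic forms in this embedding, so the constant depends only on $g$.

### 4.2. Proof of Theorem 1.6

*Choice of $n$.* Put $n=14\lceil c_7\rho_0\log(2\rho_0)\rceil$. Since $1\le h\le\rho_0\mu$, we can choose $c_7$ so large that
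$$c_5\,\frac{h+\log\big(n(c_6n)^{2g}\big)}n\le\frac{\kappa\mu}8 .\tag3$$

Next choose $c_0\ge128g^2/\kappa$ so large that $R_0\ge2g\,c_6n$.

In case (b) we have $\mu\ge c_0\log2\ge1$, so $\rho_0\le h$. After enlarging $c_0$, we may then also assume that
$$2g\log(c_6n)\le\tfrac12c_0\log h\le\tfrac12\mu\qquad\text{in case (b).}\tag4$$

*Choice of $B$.* Consider the abelian subvarieties $B\subset X$ having a coset whose intersection $S_B$ with $S$ satisfies
$$\#S_B\ \ge\ \frac{\chi(B)}{(c_6n)^{2g-\dim B}}\ \#S.\tag5$$
The variety $X$ is one of them. Choose one of least dimension $b$. As $\#S_B\le\#S$, we have
$$\chi(B)\le(c_6n)^{2g}.\tag6$$

*The projection $p(B)$ is a proper subvariety of $A$.* Suppose instead that $p(B)=A$, so that $b\geq1$. Lemma 3.2 gives $m(\mathfrak b)=\mu$ in case (a). Together with (4) and (6), it gives $m(\mathfrak b)\ge\mu/2$ in case (b).

Fix $x_0\in S_B$ and put $\Sigma=S_B-x_0\subset B$. The elements of $\Sigma(b)$ are congruent pairs. Since $\hat h^{1/2}$ is a seminorm, their heights are at most
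$$(2b)^2\mu/c_0\le\kappa\mu/8.$$

If no nonzero section of $M^n|_B$ vanished on $\Sigma(b)$, we could choose $x_1,\dots,x_r\in\Sigma(b)$ with $\Delta\ne0$. Proposition 4.1, with (3) and (6), would then give $\kappa\mu/2\le\kappa\mu/4$, which is false.

So Theorem 4.2 applies. It provides $B'\subset B$ of dimension $b'<b$ such that $S_B$ meets at most $(c_6n)^{b-b'}\chi(B)/\chi(B')$ cosets of $B'$. By the pigeonhole principle, one of these cosets satisfies (5) for $B'$. This contradicts the minimality of $b$.

*Conclusion.* Put $A_1=p(B)\neq A$ and $a=\dim A_1$. The first coordinates of the elements of $S_B$ lie in one coset of $A_1$, and $\#S_B\ge R_0^{-2g}\#S$ by (5). By the projection formula and the nefness of $p'^*L'$,
$$a!\,\chi(A_1)\le\big((p^*L)^a\cdot M^{b-a}\cdot B\big)\le(M^b\cdot B)=b!\,\chi(B).$$
With (6) this gives $\chi(A_1)\le(2g)!\,(c_6n)^{2g}\le R_0^{2g}$. ∎

## 5. The field of moduli

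### 5.1. Congruences between conjugates

**Lemma 5.1.** *Put $c_8=15^{4g^2}$. There are embeddings $\sigma,\sigma'$ of $k$ into a number field $K$, distinct on $F$, and a congruence between $A^\sigma$ and $A^{\sigma'}$ modulo an ideal $\mathfrak a\subset\mathcal O_K$, such that*
$$m(\mathfrak a)\ge\frac{\tau}{c_8d}$$
*and $(P^\sigma,P^{\sigma'})$ is congruent for every $P\in A(k)$.*

*Proof.* Let $k_1=k(A[15])$, of degree $d_1\le c_8d$. Over $k_1$ the variety $A$ has good reduction wherever it has potentially good reduction [ST, §2]. Let $K$ be the Galois closure of $k_1$ over $\mathbb Q$.

Let $\mathfrak P$ be a prime of $K$ above a rational prime $\ell$, with inertia group $I_{\mathfrak P}$. Let $\sigma:k_1\to K$ be an embedding such that $\mathfrak p=\sigma^{-1}\mathfrak P$ is a prime of good reduction. Let $\sigma'\in I_{\mathfrak P}\sigma$, and put $\nu=e_{\mathfrak P}/e_{\mathfrak p}$.

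The two maps $\mathcal O_{k_1}\to\mathcal O_K/\mathfrak P^\nu$ induced by $\sigma$ and $\sigma'$ both factor through the finite field $\mathcal O_{k_1}/\mathfrak p$. They agree modulo $\mathfrak P$. A finite field is étale over $\mathbb F_\ell$, so they are equal. This identifies the reductions of $(A,\lambda,P)^\sigma$ and $(A,\lambda,P)^{\sigma'}$ modulo $\mathfrak P^\nu$, simultaneously for all $P$.

For a pair $(\sigma,\sigma')$ that differs on $F$, let $\mathfrak a_{\sigma,\sigma'}$ be the product of all the ideals $\mathfrak P^\nu$ obtained in this way. The prime $\mathfrak P$ contributes to $m(\mathfrak a_{\sigma,\sigma'})$ the amount
$$\frac{[K_{\mathfrak P}:\mathbb Q_\ell]}{[K:\mathbb Q]}\cdot\frac{\log\ell}{e_{\mathfrak p}}.$$
The first factors add up to $1$ as $\mathfrak P$ runs over the primes above $\ell$.

Fix $\mathfrak P$ and $\mathfrak p$, and let $\mathfrak q=\mathfrak p\cap F$. There are $e_{\mathfrak p}f_{\mathfrak p}$ embeddings $\sigma$ with $\sigma^{-1}\mathfrak P=\mathfrak p$. For each of them, the orbit $I_{\mathfrak P}\sigma$ has $e_{\mathfrak p}$ elements. It maps, with fibres of equal size, onto the orbit of $\sigma|_F$, which has $e_{\mathfrak q}$ elements. So there are $e_{\mathfrak p}(1-1/e_{\mathfrak q})$ choices for $\sigma'$. Therefore
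$$\sum_{\sigma|_F\ne\sigma'|_F}m(\mathfrak a_{\sigma,\sigma'})=\sum_{\mathfrak p\ \rm good}e_{\mathfrak p}\Big(1-\frac1{e_{\mathfrak q}}\Big)\log N\mathfrak p=d_1\tau .$$
The sum is positive and has at most $d_1^2$ terms. So one of them is at least $\tau/d_1$. ∎

### 5.2. Proof of Theorem 1.3

Apply Theorem 1.6 to the congruence given by Lemma 5.1. Heights are invariant under conjugation, so $h=2h(A)$ and $\mu\ge\tau/(c_8d)$. Hence $\rho_0\le2c_8\rho$.

The polarized varieties $A^\sigma$ and $A^{\sigma'}$ are not isomorphic, because $\sigma$ and $\sigma'$ differ on $F$. For $c$ large enough, hypotheses (a) and (b) of Theorem 1.3 imply the corresponding hypotheses of Theorem 1.6. We may also assume that $c\ge2c_0c_8$ and $R\ge2c_0c_8R_0$.

(i) Put $N=\lfloor R_0^{2g}\rfloor$ and
$$S=\{(jP^\sigma,jP^{\sigma'}):0\le j\le N\}.$$
Then $\#S>R_0^{2g}$. If $2N^2\hat h(P)\le\mu/c_0$, Theorem 1.6 places two distinct multiples of $P^\sigma$ in one coset of a proper abelian subvariety. This contradicts the density of $\mathbb ZP$. Hence
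$$\hat h(P)\ge\frac{\tau}{2c_0c_8\,d}\,R_0^{-4g}\ge\frac\tau d\,R^{-4g}.$$

(ii) Take any nonempty finite set of points $P\in A(k)$ with $\hat h(P)\le\tau/(cd)$, and let $S$ be the set of the corresponding pairs $(P^\sigma,P^{\sigma'})$. Theorem 1.6 applies to $S$, and the hypothesis on $A$ forces $A_1=0$. The first coordinates of the elements of $S$ are distinct, so $R_0^{-2g}\#S\le1$. ∎

## 6. Corollaries

### 6.1. Proof of Corollary 1.4

We have $\rho\le\max\{1,1/\delta\}$, so $R$ is bounded in terms of $g$ and $\delta$. Hypothesis (b) holds as soon as $\delta h(A)\ge c\log(2h(A))$. Both assertions now follow from Theorem 1.3. ∎

### 6.2. Families

We use two standard facts about a curve $Z\subset\mathsf A_g$.

First, $h(A)$ is at most a constant times $1+h_{\bar Z}(z)$, where $h_{\bar Z}\ge0$ is any ample Weil height on $\bar Z$ [Fa].

Second, the varieties having an abelian subvariety $B\ne0,A$ with $\chi(B)$ below a given bound form a constructible subset of $\mathsf A_g$. If the generic member of $Z$ is geometrically simple, this subset meets $Z$ in a finite set.

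Suppose that $d$ is bounded, and that in a collection of members of $Z$ we have
$$h(A)\ll\log T\qquad\text{and}\qquad\tau(A)\gg\log T\tag7$$
for a parameter $T\to\infty$. Then $R$ is bounded, and hypothesis (b) holds for large $T$. So Theorem 1.3 gives both uniform bounds when $T$ is large, outside finitely many points of $Z$. It remains to check (7) in each case.

*Proof of Corollary 1.7.* Let $J_t$ be the Jacobian of $y^2=x^5+tx+1$. The quintic has discriminant $256t^5+3125$. The surface $J_0$ has complex multiplication by $\mathbb Q(\zeta_5)$ and is geometrically simple. Hence so is the generic member.

At a root $t_0$ of the discriminant, the curve is irreducible with one node. So $J_t$ degenerates as $t\to t_0$, while $J_{-t}$ does not. Thus $J_t$ and $J_{-t}$ are isomorphic as polarized varieties for only finitely many $t$.

For $t=\sqrt D$ with $|D|$ large, the field of moduli is therefore $\mathbb Q(\sqrt D)$. Every prime dividing $D$ and not dividing $10$ is ramified and of good reduction. So $\tau\ge\frac12\log(|D|/10)$, and (7) holds with $T=|D|$. ∎

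*Proof of Corollary 1.8.* Some finite cover of $\tilde Z$ carries an abelian scheme inducing the map to $\mathsf A_g$. Spreading it out, we obtain an integer $N_0$ and a model of $\bar Z$ over $\mathbb Z[1/N_0]$ with the following property: a point $z$ has potentially good reduction at every place not dividing $N_0$ at which it does not reduce into the closure of $\bar Z\smallsetminus\tilde Z$.

Outside finitely many points, the field of moduli of $z$ is $\mathbb Q(z)$.

(1) Enlarge $N_0$ so that $f$ extends to a morphism from the model to $\mathbb P^1$ whose fibre over $0$ avoids that closure. Let $\ell$ be a prime dividing $D$ but not $N_0$. Every prime of $F$ above $\ell$ is of potentially good reduction. It also has $e_{\mathfrak q}\ge2$, because $\sqrt D\in F$. Hence $\tau\ge\frac12\log(|D|/N_0)$, and (7) holds with $T=|D|$.

(2) Consider the polynomials $\phi$ of degree $e$ with integer coefficients bounded by $T$ in absolute value. There are $\asymp T^{e+1}$ of them, and almost all are irreducible. Let $z$ be a root of such a polynomial, so that $h(A)\ll\log T$.

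There are $O(Y^{(e+2)/4})$ fields of degree $e$ with discriminant at most $Y$ in absolute value [Sc2]. Each contains $O_e(T^2)$ numbers of degree $e$ and Mahler measure $O(T)$ [Sc1]. Summing over the possible contents, each field accounts for $O_e(T^2)$ polynomials.

Taking $Y=T^{1/(e+2)}$ therefore discards only $O(T^{9/4})=o(T^{e+1})$ polynomials. The exponent of a prime in the discriminant of a field of degree $e$ is bounded in terms of $e$. So, for the remaining polynomials,
$$\sum_{\ell\text{ ramified in }\mathbb Q(z)}\log\ell\gg\log T.$$

Let $G$ be an integral binary form defining $\bar Z\smallsetminus\tilde Z$, with $G=1$ if this set is empty. As polynomials in the coefficients of $\phi$, the discriminant $\operatorname{disc}\phi$ and the resultant $\operatorname{Res}(\phi,G)$ are coprime. Indeed, the first is absolutely irreducible of degree at least $2$, and the second is a product of linear forms over $\overline{\mathbb Q}$.

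By Ekedahl's sieve [Ek], the upper density of those $\phi$ for which these two integers share a prime factor larger than $y$ tends to $0$ as $y\to\infty$. So for almost all $\phi$ they share no prime factor larger than $\log\log T$.

For these $\phi$, the ramified primes dividing $N_0\operatorname{Res}(\phi,G)$ contribute $O(\log\log T)$ to the sum above. At all other primes the reduction is potentially good. Hence $\tau(A)\gg\log T$, and (7) holds. ∎
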